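```latex
\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Cov}{\mathsf C}
\newcommand{\En}{\mathcal E}
\newcommand{\bm}{\mathbf m}
\newcommand{\bk}{\mathbf k}

\title{A note on the sharpness of the phase transition\\ of the XY model in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nearest-neighbour XY model on $\Z^d$, $d\ge4$, has no intermediate phase: correlations decay exponentially at every temperature above the one at which a spontaneous magnetization appears. The main case is $d=4$, where the infrared bound does not control the bubble diagram. We also prove sharpness for the XY chain with couplings $|x-y|^{-1-\alpha}$ for every $0<\alpha<1$, including the range where the bubble diagram diverges like a power. The proof combines the infrared bound with a new differential inequality, which prevents that bound from being saturated on an interval of temperatures. The nearest-neighbour model on $\Z^3$ is left open.
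\end{abstract}

\section{Motivation}

A ferromagnet has two candidate critical points: the one where the susceptibility diverges, and the one where a spontaneous magnetization appears. The transition is called sharp when they agree. Aizenman, Barsky and Fern\'andez \cite{ABF87} proved this for the Ising model. See \cite{DT16} for another proof, \cite{DRT19} for Potts models, and \cite{PV26,EHL26} for recent results on real-valued spins. These arguments work in every dimension, so they cannot carry over to the XY model. Indeed, on $\Z^2$ that model is never magnetized \cite{MW66}, yet its correlations decay slowly at low temperature \cite{FS81}. For $d\ge3$ there is a magnetized phase \cite{FSS76}, and no intermediate phase is expected. High-dimensional XY models have been studied by random walk methods, from \cite{Fro82} to \cite{DMPS26}, but sharpness is listed in \cite{DL26} as a key open problem in every dimension $d\ge3$.

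One standard step of our proof follows an argument that Duminil-Copin and Tassion \cite{DT17} used to prove locality of the critical temperature of Potts models. They test the infrared bound against the difference between the uniform measures on a finite set and on a large torus, and conclude that order seen locally must also be seen globally. Read quantitatively, this says that correlations in an unmagnetized phase are at most of the order of the Green function. We show that if they come close to this ceiling on many scales, a slight increase of the inverse temperature pushes them through it.

\section{About sharpness for the XY model}

\paragraph{The XY model}
Let $V$ be a finite set with couplings $K_{uv}=K_{vu}\ge0$ and $K_{uu}=0$. The XY model $\langle\cdot\rangle$ is the law on $\theta\in(\R/2\pi\Z)^V$ whose density with respect to the uniform measure is
\[
\frac1Z\exp\Big(\sum_{\{u,v\}}K_{uv}\cos(\theta_u-\theta_v)\Big).
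\]
For $p,q\in\Z^V$, set $f(p):=\langle\cos(p\cdot\theta)\rangle$ and $G(x,y):=f(\delta_x-\delta_y)$, and let
\[
\Cov(p,q):=\tfrac12\big[f(p+q)+f(p-q)\big]-f(p)f(q)
\]
be the covariance of $\cos(p\cdot\theta)$ and $\cos(q\cdot\theta)$. Ginibre's inequalities \cite{Gin70} state that $f\ge0$ and $\Cov\ge0$. Since $\partial f(p)/\partial K_{uv}=\Cov(p,\delta_v-\delta_u)$, the function $f$ is non-decreasing in the couplings. In particular, merging vertices can only increase $G$.

On $\Z^d$ we take $K_{uv}=\beta J_{uv}$, where $J_{uv}=J(v-u)$ is one of the following interactions:
\begin{itemize}
\item[(NN)] $J(x)=\mathbf 1[|x|_1=1]$, in which case we set $\alpha:=2$;
\item[(LR)] $J(x)=|x|_1^{-d-\alpha}$ for $x\neq0$, with $0<\alpha<2$.
\end{itemize}
We always assume that $\alpha<d$. In both cases $\hat J(0)-\hat J(\bk)\ge c|\bk|^\alpha$ on $[-\pi,\pi]^d$. Write $\Lambda_n:=[-n,n]^d\cap\Z^d$.

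The free measure on a finite set $\Lambda$ keeps only the couplings inside $\Lambda$, and its two-point function is denoted by $G_\Lambda$. By monotonicity, it converges to a translation-invariant measure as $\Lambda\nearrow\Z^d$. For this measure we write
\[
G_\beta(x):=G(0,x),\qquad \chi_n(\beta):=\sum_{x\in\Lambda_n}G_\beta(x),\qquad \chi(\beta):=\sum_{x\in\Z^d}G_\beta(x).
\]
Aligned boundary conditions are obtained by merging all vertices outside $\Lambda$ into one vertex $\mathfrak g$ and adding up their couplings. The magnetization $m_\Lambda(x):=G(x,\mathfrak g)$ decreases, as $\Lambda\nearrow\Z^d$, to a limit $m^*(\beta)$ which does not depend on $x$. The critical point
\[
\beta_c:=\inf\{\beta\ge0:m^*(\beta)>0\}
\]
is positive and finite \cite{FSS76,FILS78}.

\begin{conjecture}[Sharpness]\label{conj}
For the nearest-neighbour model with $d\ge3$, the function $G_\beta$ decays exponentially for every $\beta<\beta_c$.
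\end{conjecture}

\paragraph{Duplicated variables}
We recall Ginibre's construction on a finite set $V$. We identify a pair $e=\{u,v\}$ with the vector $\delta_v-\delta_u$, up to sign. Take two independent configurations and write them as $\theta=a+b$ and $\theta'=a-b$; this map preserves the uniform measure. The pair $(a,b)$ has density $Z^{-2}\exp(2\sum_eK_e\cos(e\cdot a)\cos(e\cdot b))$, and we write $\mathbf E$ for the expectation. Expanding the exponential gives, for continuous $F$ and $F'$,
\begin{equation}\label{eq:form}
(F,F'):=\mathbf E\big[F(a)\overline{F'(b)}\big]=\frac1{Z^2}\sum_{\mathbf n}\Big(\prod_e\frac{(2K_e)^{n_e}}{n_e!}\Big)F_{\mathbf n}\overline{F'_{\mathbf n}},
\end{equation}
where $F_{\mathbf n}:=\int F(a)\prod_e\cos(e\cdot a)^{n_e}\,da$. Hence $(\cdot,\cdot)$ is a positive semi-definite Hermitian form. Let $\|\cdot\|$ be its seminorm. The characters $\psi_p(a):=\exp(ip\cdot a)$ satisfy $\psi_{p+q}(a)\overline{\psi_{p-q}(b)}=\exp(ip\cdot\theta'+iq\cdot\theta)$, so that
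\begin{equation}\label{eq:gram}
(\psi_{p+q},\psi_{p-q})=f(p)f(q)\qquad\text{and}\qquad 2\,\Cov(p,q)=\|\psi_{p+q}-\psi_{p-q}\|^2 .
\end{equation}

The second identity shows that $\Cov\ge0$. Our first result improves this to a lower bound which involves only the two-point function.

\begin{proposition}\label{prop:main}
For any finite XY model and any $o,x,u,v\in V$,
\[
\Cov(\delta_o-\delta_x,\delta_v-\delta_u)\ \ge\ \tfrac12\Big(\sqrt{G(o,u)G(v,x)}-\sqrt{G(o,v)G(u,x)}\Big)^2 .
\]
\end{proposition}

\begin{proof}
Let $p,q,w\in\Z^V$. Apply the Cauchy--Schwarz inequality to $\psi_{p+q+2w}$ and $\psi_{p+q}-\psi_{p-q}$. By \eqref{eq:gram}, it reads
\[
\big[f(p+q+w)f(w)-f(p+w)f(q+w)\big]^2\le 2\,\Cov(p,q)\,f(p+q+2w).
\]
Choose $p=\delta_o-\delta_x$, $q=\delta_v-\delta_u$ and $w=\delta_u-\delta_o$. The left-hand side becomes $(A-B)^2$, with $A:=G(o,u)G(v,x)$ and $B:=G(o,v)G(u,x)$. The classical Gaussian inequality, recalled in Lemma~\ref{lem:walk}(i) below, gives
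\[
f(p+q+2w)=f(\delta_u+\delta_v-\delta_o-\delta_x)\le A+B.
\]
The claim follows since $(A-B)^2\ge(\sqrt A-\sqrt B)^2(A+B)$.
\end{proof}

Applying Cauchy--Schwarz in duplicated variables is also the mechanism behind the inequality of Regev and Stephens-Davidowitz for Gaussians on lattices \cite{RS17}. To see what Proposition~\ref{prop:main} offers, sum it formally over $x$, $u$ and $v$:
\begin{equation}\label{eq:formal}
\frac{d}{d\beta}\log\chi\ \ge\ \tfrac12\sum_{\{u,v\}}J_{uv}\Big(\sqrt{G_\beta(u)}-\sqrt{G_\beta(v)}\Big)^2 .
\end{equation}
If $G_\beta(x)$ is of the order of the Green function $|x|^{\alpha-d}$, every dyadic scale contributes a constant to the right-hand side. We will use a truncated version of \eqref{eq:formal}.

\section{The conjecture in dimension four and higher}

Our main result is the following.

\begin{theorem}\label{thm:nn}
Consider the nearest-neighbour XY model on $\Z^d$ with $d\ge4$. For every $\beta<\beta_c$, there exists $c>0$ such that $G_\beta(x)\le\exp(-c|x|_1)$ for all $x\in\Z^d$.
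\end{theorem}

The same proof applies to power-law interactions.

\begin{theorem}\label{thm:lr}
Consider the interaction {\rm(LR)} on $\Z^d$, $d\ge1$. If $\alpha<1$ or $\alpha\le d/2$, then $\chi(\beta)<\infty$ for every $\beta<\beta_c$.
\end{theorem}

The case $d=3$ of Conjecture~\ref{conj} is not settled here. Section~\ref{sec:last} explains what the method gives in that dimension.

The method is, however, not confined to models above their upper critical dimension. For $d=4$, the infrared bound allows the bubble diagram $\sum_xG_\beta(x)^2$ to diverge logarithmically. For the chain with $1/2<\alpha<1$, the bubble diagram diverges like a power at $\beta_c$, and mean-field exponents are not expected. Both cases rest on Proposition~\ref{prop:main}. Note also that the chain is never magnetized when $\alpha\ge1$ (see \cite{Sim81} for $\alpha=1$), so Theorem~\ref{thm:lr} covers every power-law chain which has a magnetized phase.

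Our argument is by contradiction, and it does not identify the rate at which the susceptibility diverges.

\begin{question}
For the nearest-neighbour model on $\Z^4$, show that $\chi(\beta)=(\beta_c-\beta)^{-1+o(1)}$ as $\beta\nearrow\beta_c$.
\end{question}

\section{Proof of Theorems~\ref{thm:nn} and \ref{thm:lr}}

Unless stated otherwise, the positive constants $c$ and $C$ depend only on $J$. We drop $\beta$ from the notation when it is fixed. For a finite set $S\ni0$, define, as in \cite{DT16},
\[
\varphi_\beta(S):=\frac\beta2\sum_{u\in S,\,v\notin S}G_S(0,u)J_{uv}.
\]
We will deduce both theorems from the following statement.

\begin{theorem}\label{thm:core}
Assume that $\alpha<1$ or $\alpha\le d/2$. If $\sup_{n\ge1}n^{-\alpha}\chi_n(\beta_0)<\infty$, then for every $\beta<\beta_0$ there exists $\ell\ge1$ such that $\varphi_\beta(\Lambda_\ell)<1$.
\end{theorem}

\paragraph{Classical correlation inequalities}
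The next lemma collects the Gaussian inequality \cite{Bri77}, Fr\"ohlich's tree diagram bound \cite{Fro82} and the Simon--Lieb inequality \cite{Sim80,Lie80,Riv80}. We derive the precise forms that we need from the random walk expansion of \cite{BFS82}.

\begin{lemma}\label{lem:walk}
Consider a finite XY model and set $\bar G(z,y):=\mathbf 1[z=y]+\frac12\sum_{z'}K_{zz'}G(z',y)$. Then $G\le\bar G$, and the following hold.
\begin{itemize}
\item[(i)] For all $x_1,\dots,x_4\in V$,
\begin{multline*}
0\le G(x_1,x_3)G(x_2,x_4)+G(x_1,x_4)G(x_2,x_3)-f(\delta_{x_1}+\delta_{x_2}-\delta_{x_3}-\delta_{x_4})\\
\le 2\sum_zG(x_1,z)G(x_2,z)\bar G(z,x_3)\bar G(z,x_4).
\end{multline*}
\item[(ii)] For $S\subset V$, $x\in S$ and $y\notin S$, we have $G(x,y)\le\frac12\sum_{u\in S,\,v\notin S}G_S(x,u)K_{uv}G(v,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nu_0$ be the uniform probability measure on the unit circle of $\mathbb C$. For $m\ge1$, let $\nu_m$ have density $(1-|\sigma|^2)^{m-1}/(\pi(m-1)!)$ on the unit disc. Then $\int|\sigma|^{2n}d\nu_m=n!/(n+m)!$. Checking on monomials, we get $\int\sigma F\,d\nu_m=\int(\partial F/\partial\bar\sigma)\,d\nu_{m+1}$ whenever $F$ is an entire function of $(\sigma,\bar\sigma)$. For $\bm\in\mathbb N^V$, set
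\[
[F]_{\bm}:=\frac1Z\int F\exp\Big(\tfrac12\sum_{u,v}K_{uv}\sigma_u\bar\sigma_v\Big)\prod_ud\nu_{m_u}(\sigma_u),
\]
so that $[F]_0=\langle F\rangle$ with $\sigma_u=\exp(i\theta_u)$. For a walk $\gamma$, let $K_\gamma$ be the product of $\frac12K_{uv}$ over its steps. Let $\bm_\gamma$ count its visits to each vertex, endpoints included. Iterating the integration by parts gives, for a polynomial $F$,
\begin{equation}\label{eq:ibp}
[\sigma_xF]_{\bm}=\sum_y\sum_{\gamma:x\to y}K_\gamma\,[\partial F/\partial\bar\sigma_y]_{\bm+\bm_\gamma}.
\end{equation}
The remainder tends to zero because $\nu_m$ has mass $1/m!$. In particular, $G(x,y)=\sum_{\gamma:x\to y}W(\gamma)$ with $W(\gamma):=K_\gamma[1]_{\bm_\gamma}$.

Given the moduli $t_u=|\sigma_u|\le1$, the angles form an XY model with the smaller couplings $K_{uv}t_ut_v$. Call its partition function $Z(t)$. Ginibre's inequalities have three consequences.
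\begin{itemize}
\item[(a)] $\sum_{\gamma:x\to y}K_\gamma[1]_{\bm+\bm_\gamma}=[\sigma_x\bar\sigma_y]_{\bm}\le[1]_{\bm}\,G(x,y)$.
\item[(b)] The ratio $Z(t)/Z$, and hence $[1]_{\bm}$, is non-increasing in each coupling. This is seen by differentiating its logarithm.
\item[(c)] If $\bm$ and $\bm'$ have disjoint supports, then $[1]_{\bm+\bm'}\ge[1]_{\bm}[1]_{\bm'}$. Indeed, (b) gives $Z(tt')/Z(t')\ge Z(t)/Z$. Integrate $t$ and $t'$ against the radial parts of the measures indexed by $\bm$ and $\bm'$.
\end{itemize}
Cutting a walk just after its first visit to $z$ and using (a), we find
\begin{equation}\label{eq:split}
\sum_{\gamma:x\to y,\ \gamma\ni z}W(\gamma)\le G(x,z)\bar G(z,y).
\end{equation}
The choice $z=x$ gives $G\le\bar G$. Applying \eqref{eq:ibp} twice gives
\[
f(\delta_{x_1}+\delta_{x_2}-\delta_{x_3}-\delta_{x_4})=\sum_{\gamma:x_1\to x_3}\ \sum_{\gamma':x_2\to x_4}K_\gamma K_{\gamma'}[1]_{\bm_\gamma+\bm_{\gamma'}}+(x_3\leftrightarrow x_4).
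\]
The first inequality in (i) follows from (a). For the second, keep only the vertex-disjoint pairs of walks, apply (c), and bound the total weight $W(\gamma)W(\gamma')$ of the intersecting pairs by \eqref{eq:split}. For (ii), cut the walk at its first exit from $S$. Apply (a) to the second part, and use (b) in the first part to remove all couplings which are not inside $S$.
\end{proof}

Part (ii) yields the usual finite-size criterion. The averaging over boxes in the second half of the next lemma is familiar from long-range percolation \cite{BB22}.

\begin{lemma}\label{lem:phi}
\begin{itemize}
\item[(i)] If $\varphi_\beta(S)<1$ for some finite $S\ni0$, then $m^*(\beta)=0$ and $\chi(\beta)<\infty$. In case {\rm(NN)}, $G_\beta$ decays exponentially.
\item[(ii)] If $\varphi_\beta(\Lambda_\ell)\ge1$ for all $\ell\ge1$, and if $\kappa\in(0,1)$ satisfies $\kappa\le\alpha$, then $\chi_n(\beta)\ge c\,n^\kappa$ for all $n\ge1$, with $c=c(J,\beta,\kappa)$.
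\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:walk}(ii) with $y=\mathfrak g$ and let $\Lambda\nearrow\Z^d$. This gives $m^*\le\varphi_\beta(S)m^*$. With free boundary conditions, the same inequality shows that $M:=\max_{x}\sum_yG_\Lambda(x,y)$ satisfies $M\le|S|+\varphi_\beta(S)M$, so $\chi<\infty$. In case (NN), it gives $G(x)\le\varphi_\beta(S)\max_vG(x-v)$ for $x\notin S$, where $v$ ranges over the neighbours of $S$. Iterating this proves exponential decay.

For (ii), note that $\sum_{v\notin\Lambda_\ell}J_{uv}\le C(\ell-|u|_\infty+1)^{-\kappa}$ for $u\in\Lambda_\ell$. Summing $\varphi_\beta(\Lambda_\ell)\ge1$ over $1\le\ell\le n$ gives $n\le C(\kappa)\beta\,n^{1-\kappa}\chi_n$.
\end{proof}

We also need two standard regularity estimates.

\begin{lemma}\label{lem:reg}
For all $n\ge1$ and $z\in\Z^d$, and all $y$ with $|y|_\infty=n$,
\[
\sum_{x\in\Lambda_{3n}}G(x-z)\le C\chi_n\qquad\text{and}\qquad G(y)\le Cn^{-d}\chi_n .
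\]
\end{lemma}

\begin{proof}
Let $Q=\{0,\dots,n\}^d$ and $\omega(x):=|Q\cap(Q+x)|/|Q|$. The function $\omega$ is at most $\mathbf 1_{\Lambda_n}$, and it is at least $2^{-d}$ on $\Lambda_{n/2}$. The convolution $\omega*G$ is positive definite, so it is maximal at $0$, where it is at most $\chi_n$. Covering $\Lambda_{3n}$ by $7^d$ translates of $\Lambda_{n/2}$ proves the first bound.

The second bound follows from the Messager--Miracle-Sol\'e inequality \cite{MM77,MMP78}, whose proof we recall. Let $\mathcal R$ be the reflection in a hyperplane $\{x_i=s/2\}$ or $\{x_i\pm x_j=s\}$, with $s\in\Z$, and work in a finite $\mathcal R$-invariant set. Write $\theta_u=a_u+b_u$ and $\theta_{\mathcal Ru}=a_u-b_u$ for $u$ on one side, with $b_u=0$ on the hyperplane. For distinct $u,v$ on that side, we have $J_{uv}\ge J_{u\,\mathcal Rv}$. Hence, up to a constant, the exponent in the density is a non-negative combination of the functions
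\[
\cos(a_u-a_v)\cos b_u\cos b_v,\qquad\cos(a_u-a_v)\sin b_u\sin b_v,\qquad\cos^2b_u .
\]
Every product of such functions has a non-negative integral. Therefore, for $x,y$ on the same side,
\[
G(x,y)-G(x,\mathcal Ry)=2\langle\cos(a_x-a_y)\sin b_x\sin b_y\rangle\ge0.
\]
It follows that $G(x)$ is non-increasing in each $|x_i|$ and that $G(x)\ge G(|x|_1,0,\dots,0)$. Thus $G(y)\le G(x)$ whenever $|x|_1\le|y|_\infty$, and we average over these $x$.
\end{proof}

Finally, in the infinite-volume free measure, set $\Cov_x(u,v):=\Cov(\delta_0-\delta_x,\delta_v-\delta_u)$ and
\[
D_n(\beta):=\sum_{x\in\Lambda_n}\sum_{\{u,v\}}J_{uv}\,\Cov_x(u,v)\in[0,\infty].
\]
In finite volume, the analogous quantity is the derivative of $\chi_n$ in $\beta$. All its terms are non-negative, so Fatou's lemma gives
\begin{equation}\label{eq:fatou}
\log\frac{\chi_n(\beta')}{\chi_n(\beta)}\ \ge\ \int_\beta^{\beta'}\frac{D_n(t)}{\chi_n(t)}\,dt\qquad\text{for }\beta<\beta'.
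\end{equation}

\paragraph{The infrared bound}
Let $\T$ be a $d$-dimensional torus with even side lengths, carrying the periodized couplings, and let $\T^*$ be its set of momenta. Both (NN) and (LR) are reflection positive. The infrared bound \cite{FSS76,FILS78} (see also \cite{Bis09}) states that for every $v\in\R^\T$ with $\sum_xv_x=0$,
\begin{equation}\label{eq:irb}
\sum_{x,y\in\T}v_xv_yG_\T(x,y)\le\frac{2}{\beta|\T|}\sum_{\bk\in\T^*\setminus\{0\}}\frac{|\hat v(\bk)|^2}{\hat J(0)-\hat J(\bk)},
\end{equation}
where $\hat v(\bk):=\sum_xv_x\exp(i\bk\cdot x)$. The following well-known consequence is obtained by the argument of \cite{DT17}.

\begin{lemma}\label{lem:irb}
If $\beta>0$ and $m^*(\beta)=0$, then $\chi_n(\beta)\le Cn^\alpha/\beta$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Let $E=\Lambda_{2n}$, viewed inside a large cubic torus. Apply \eqref{eq:irb} to $v=|E|^{-1}\mathbf 1_E-|\T|^{-1}$. For $|\bk|\le1/n$, we bound $|\hat v(\bk)|$ by $1$. For the other momenta we use Parseval's identity. This gives
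\begin{equation}\label{eq:locglob}
\frac1{|E|^2}\sum_{x,y\in E}G_\T(x,y)\le\frac1{|\T|}\sum_{y\in\T}G_\T(0,y)+\frac C\beta\Big(n^{\alpha-d}+\frac1{|\T|}\sum_{0<|\bk|\le1/n}|\bk|^{-\alpha}\Big).
\end{equation}
Let the side length tend to infinity. Since $\alpha<d$, the bracket is eventually at most $Cn^{\alpha-d}$. By monotonicity, $\liminf G_\T(x,y)\ge G(y-x)$.

To bound $G_\T(0,y)$, fix $R$ and merge all vertices outside $\Lambda_R\cup(y+\Lambda_R)$. As the distance from $0$ to $y$ grows, we obtain two copies of the aligned model in $\Lambda_R$, glued at $\mathfrak g$. The two-point function of this model is $m_{\Lambda_R}(0)^2$. Letting $R\to\infty$, the first term on the right of \eqref{eq:locglob} has limit superior at most $m^*(\beta)^2=0$. Hence
\[
|\Lambda_n|\,\chi_n\le\sum_{x,y\in E}G(y-x)\le Cn^{d+\alpha}/\beta .\qedhere
\]
\end{proof}

\paragraph{Beating the infrared bound}
Set $\rho_k(\beta):=2^{-k\alpha}\chi_{2^k}(\beta)$. Lemma~\ref{lem:irb} says that this sequence is bounded when there is no magnetization. The next proposition is the heart of the proof.

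\begin{proposition}\label{prop:beat}
If $\sup_k\rho_k(\beta_0)<\infty$, then $\sum_k\rho_k(\beta)^2<\infty$ for every $\beta<\beta_0$.
\end{proposition}

We need a version of Hardy's inequality in a box. Let $\En_n(g):=\sum_{\{u,v\}\subset\Lambda_n}J_{uv}(g(u)-g(v))^2$, and let $\En(g)$ be the same sum over all of $\Z^d$.

\begin{lemma}\label{lem:hardy}
For $n=2^k$ and $g:\Lambda_n\to\R$,
\[
\sum_{i=0}^k2^{-i\alpha}\sum_{x\in\Lambda_{2^i}}g(x)^2\le C\,\En_n(g)+Cn^{-\alpha}\sum_{x\in\Lambda_n}g(x)^2 .
\]
\end{lemma}

\begin{proof}
Let $h$ be finitely supported. Write $h=\sum_{j\ge0}h_j$, where $\hat h_j$ is the restriction of $\hat h$ to $\{2^{-j-1}\pi<|\bk|_\infty\le2^{-j}\pi\}$. Then $\En(h)\ge c\sum_j2^{-j\alpha}\|h_j\|_2^2$ and $\|h_j\|_\infty\le2^{-jd/2}\|h_j\|_2$. Therefore
\[
2^{-i\alpha/2}\|h\|_{\ell^2(\Lambda_{2^i})}\le C\sum_{j\ge0}2^{(j-i)\alpha/2}\min\{1,2^{(i-j)d/2}\}\cdot2^{-j\alpha/2}\|h_j\|_2 .
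\]
The kernel is summable in $j-i$ because $0<\alpha<d$. Young's inequality gives
\[
\sum_{i\ge0}2^{-i\alpha}\|h\|^2_{\ell^2(\Lambda_{2^i})}\le C\En(h).
\]
Now take $h=\zeta g$ with $\zeta(x):=\min\{1,(2-2|x|_\infty/n)_+\}$. Since $\sum_vJ_{uv}(\zeta(u)-\zeta(v))^2\le Cn^{-\alpha}$ for every $u$, we have $\En(\zeta g)\le2\En_n(g)+Cn^{-\alpha}\sum_xg(x)^2$. This bounds the terms $i<k$, as $\zeta=1$ on $\Lambda_{n/2}$. The term $i=k$ already appears on the right-hand side.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:beat}]
We first work at an arbitrary inverse temperature. Let $n=2^k$. For $u\in\Lambda_n$, set
\[
H(u):=\sum_{x\in\Lambda_{2n}}G(x-u)\qquad\text{and}\qquad g(u):=\sqrt{G(u)/H(u)}.
\]
By Lemma~\ref{lem:reg}, we have $\chi_n\le H(u)\le C\chi_n$, and in particular $\chi_{2n}\le C\chi_n$.

Proposition~\ref{prop:main} passes to the infinite-volume limit. Sum it over $x\in\Lambda_{2n}$ and use the triangle inequality in $\ell^2(\Lambda_{2n})$. For $u,v\in\Lambda_n$, this gives
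\[
\sum_{x\in\Lambda_{2n}}\Cov_x(u,v)\ge\tfrac12\Big(\sqrt{G(u)H(v)}-\sqrt{G(v)H(u)}\Big)^2\ge\tfrac12\chi_n^2\,\big(g(u)-g(v)\big)^2 .
\]
Hence $D_{2n}\ge\frac12\chi_n^2\En_n(g)$. Since $cG\le\chi_ng^2\le G$ on $\Lambda_n$, Lemma~\ref{lem:hardy} yields
\begin{equation}\label{eq:key}
\frac{D_{2n}}{\chi_{2n}}\ \ge\ c\,\chi_n\En_n(g)\ \ge\ c\sum_{i=0}^k\rho_i-C\rho_k .
\end{equation}

Now fix $\beta<\beta_0$. Put $A:=\sup_k\rho_k(\beta_0)$ and $s_k:=\sum_{i\le k}\rho_i(\beta)$. For $t\in[\beta,\beta_0]$, monotonicity gives $\rho_i(\beta)\le\rho_i(t)\le A$. Inserting \eqref{eq:key} in \eqref{eq:fatou}, we obtain
\[
\rho_{k+1}(\beta)\le A\exp\big(-(\beta_0-\beta)(c\,s_k-CA)\big)\le C'\exp(-c's_{k+1}),
\]
where $c',C'>0$ do not depend on $k$. In the last step we used $s_{k+1}\le s_k+A$. Consequently,
\[
\sum_{k\ge0}\rho_{k+1}(\beta)^2\le C'\sum_{k\ge0}(s_{k+1}-s_k)\exp(-c's_{k+1})\le C'\int_0^\infty\exp(-c's)\,ds<\infty .\qedhere
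\]
\end{proof}

\paragraph{From a finite bubble diagram to the finite-size criterion}
The use of the bubble diagram to bound the derivative of the susceptibility from below goes back to \cite{Aiz82,Fro82}. The tree diagram bound controls $\Cov_x(u,v)$ only when $u$ and $v$ are far apart, so we must first compare distant pairs with edges. The following lemma is a quantitative form of an argument of Messager, Miracle-Sol\'e and Pfister \cite{MMP78}.

\begin{lemma}\label{lem:move}
In a finite XY model, let $e_1,\dots,e_R$ be the steps of a path from $u$ to $v$, with $K_{e_i}\ge\beta>0$ for all $i$. For every $\varepsilon\in(0,1)$, there exists $C=C(R,\beta,\varepsilon)$ such that for all $p\in\Z^V$,
\[
\Cov(p,\delta_v-\delta_u)\le C\Big(\sum_{i=1}^R\Cov(p,e_i)\Big)^{1-\varepsilon}.
\]
\end{lemma}

\begin{proof}
Orient the steps so that $e_1+\dots+e_R=\delta_v-\delta_u$. Since $\Cov\le1$ and $\varepsilon$ is arbitrary, induction on $R$ reduces the claim to the inequality
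\begin{equation}\label{eq:step}
\Cov(p,q+e)\le C(\beta,\varepsilon)\,\Cov(p,q)^{1-\varepsilon}+2\,\Cov(p,e)
\end{equation}
for $q\in\Z^V$ and $K_e\ge\beta$.

Let $P$, $Q$ and $E$ be the cosines of $p\cdot\theta$, $q\cdot\theta$ and $e\cdot\theta$, and let primes refer to $\theta'$. Set $F(a):=\sin(p\cdot a)\sin(q\cdot a)$ and $\tilde F(a):=F(a)\cos(e\cdot a)$. Then
\[
(P-P')(Q-Q')=4F(a)F(b)\qquad\text{and}\qquad E+E'=2\cos(e\cdot a)\cos(e\cdot b).
\]
The first identity gives $\Cov(p,q)=2\|F\|^2$. Now multiply the two identities and take expectations, using $(Q-Q')(E+E')=(QE-Q'E')+(QE'-Q'E)$. We get
\[
8\|\tilde F\|^2=\Cov(p,q+e)+\Cov(p,q-e)+2f(e)\Cov(p,q)-2f(q)\Cov(p,e).
\]
Thus $\Cov(p,q+e)\le8\|\tilde F\|^2+2\Cov(p,e)$, and it remains to bound $\|\tilde F\|$. Define
\[
h(s):=\mathbf E\Big[F(a)F(b)\exp\Big(2K_e(\exp(s)-1)\cos(e\cdot a)\cos(e\cdot b)\Big)\Big].
\]
By \eqref{eq:form}, $h(s)=\sum_{n\ge0}h_n\exp(ns)$ with $h_n\ge0$. So $h$ either vanishes identically or is log-convex. Moreover $h(0)=\|F\|^2$, $h'(0)=2K_e\|\tilde F\|^2$ and $h(1)\le\exp(4K_e)$. In the log-convex case, $h'(0)\le h(0)\log(h(1)/h(0))$, which gives
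\[
\|\tilde F\|^2\le\|F\|^2\Big(2+\frac1{2\beta}\log\frac1{\|F\|^2}\Big)\le C(\beta,\varepsilon)\|F\|^{2(1-\varepsilon)} .
\]
This proves \eqref{eq:step}.
\end{proof}

\begin{proposition}\label{prop:bubble}
If $\sum_xG_{\beta_1}(x)^2<\infty$, then for every $\beta<\beta_1$ there exists $\ell\ge1$ such that $\varphi_\beta(\Lambda_\ell)<1$.
\end{proposition}

\begin{proof}
Suppose that this fails for some $\beta\in(0,\beta_1)$. Constants may now depend on $\beta$ and $\beta_1$, but they are uniform in $t\in[\beta,\beta_1]$. By Lemma~\ref{lem:phi}(ii) and monotonicity, $\chi_n(t)\ge cn^\kappa$ with $\kappa:=\min\{\alpha,1/2\}$.

We work at inverse temperature $t$ and write $\bar G:=\delta_0+\frac t2J*G$. Apply Lemma~\ref{lem:walk}(i) to the two four-point functions in the definition of $\Cov_x(u,v)$, and discard one non-negative pairing. This gives
\begin{equation}\label{eq:tree}
2\,\Cov_x(u,v)\ge G(u)G(x-v)-4\sum_z\bar G(z)\bar G(x-z)\bar G(u-z)\bar G(v-z).
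\end{equation}
The function $\bar G_{\beta_1}$ is square summable and dominates $\bar G$. In particular,
\[
\tau(y):=\sum_w\bar G_{\beta_1}(w)\bar G_{\beta_1}(w+y)\longrightarrow0\qquad\text{as }|y|\to\infty .
\]
Take $v=u+y$ and $n\ge|y|_\infty$, and sum \eqref{eq:tree} over $u\in\Lambda_n$ and $x\in\Lambda_{3n}$. The first term contributes at least $\chi_n^2$. By Lemma~\ref{lem:reg}, the sum of $\bar G$ over any translate of $\Lambda_{3n}$ is at most $C\chi_n$. Summing first over $x$ and then setting $w=u-z$, we see that the second term contributes at most
\[
C\chi_n\sum_w\bar G(w)\bar G(w+y)\sum_{u\in\Lambda_n}\bar G(u-w)\le C\tau(y)\chi_n^2 .
\]
Fix $y\ne0$ such that the last expression is at most $\chi_n^2/2$. Then
\[
\sum_{x\in\Lambda_{3n}}\sum_{u\in\Lambda_n}\Cov_x(u,u+y)\ge\tfrac14\chi_n^2 .
\]

Fix a nearest-neighbour path from $0$ to $y$, and apply Lemma~\ref{lem:move} to its translates with $\varepsilon=\kappa/(4d)$. Each edge of $\Z^d$ has $J$-weight one and lies on a bounded number of these translates. H\"older's inequality thus gives
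\[
\chi_n^2\le C\,n^{2d\varepsilon}D_{3n}^{1-\varepsilon}=C\,n^{\kappa/2}D_{3n}^{1-\varepsilon}.
\]
As $\chi_n\ge cn^\kappa$, this forces $D_{3n}\ge1$ for $n$ large, and hence $D_{3n}\ge c\,n^{-\kappa/2}\chi_n^2$. Using $\chi_{3n}\le C\chi_n$, we obtain $D_{3n}(t)/\chi_{3n}(t)\ge c\,n^{\kappa/2}$ for all $t\in[\beta,\beta_1]$. By \eqref{eq:fatou}, $\chi_{3n}(\beta_1)\ge\exp(c\,n^{\kappa/2})$ for $n$ large. This contradicts $\chi_{3n}\le|\Lambda_{3n}|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let $\beta<\beta_1<\beta_0$. By Proposition~\ref{prop:beat}, $\sum_k\rho_k(\beta_1)^2<\infty$.

Suppose first that $\alpha<1$. Since $\rho_k(\beta)\le\rho_k(\beta_1)$ tends to zero, the conclusion of Lemma~\ref{lem:phi}(ii) with $\kappa=\alpha$ fails. Hence $\varphi_\beta(\Lambda_\ell)<1$ for some $\ell$.

Suppose now that $\alpha\le d/2$. The second bound of Lemma~\ref{lem:reg} gives, at any inverse temperature,
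\begin{equation}\label{eq:shell}
\sum_{2^{k-1}<|x|_\infty\le2^k}G(x)^2\le C\,2^{-kd}\chi_{2^k}^2=C\,2^{k(2\alpha-d)}\rho_k^2 .
\end{equation}
So the bubble diagram is finite at $\beta_1$, and Proposition~\ref{prop:bubble} applies.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:nn} and \ref{thm:lr}]
Let $\beta<\beta_0<\beta_c$. Since $m^*(\beta_0)=0$, Lemma~\ref{lem:irb} provides the assumption of Theorem~\ref{thm:core}. In case (NN), the condition $\alpha\le d/2$ is exactly $d\ge4$. We conclude by Lemma~\ref{lem:phi}(i). No prefactor is needed in Theorem~\ref{thm:nn}, because $G_\beta(x)<1$ for $x\ne0$.
\end{proof}

\section{Comparison with thick tori and with dimension three}\label{sec:last}

For Potts models, the locality theorem of \cite{DT17} takes one inequality from the infrared bound and the other from sharpness. Now that sharpness is available, we get the analogous statement for the XY model in the same range of dimensions. On $\bbbG_n:=\Z^r\times(\Z/2n\Z)^{d-r}$, define the critical point of the nearest-neighbour model through the spontaneous magnetization, as before.

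\begin{corollary}
For $d>r\ge3$, we have $\beta_c(\bbbG_n)\to\beta_c(\Z^d)$ as $n\to\infty$.
\end{corollary}

\begin{proof}
If $\beta<\beta_c(\Z^d)$, then $\varphi_\beta(\Lambda_\ell)<1$ for some $\ell$. This quantity is the same on $\bbbG_n$ for $n$ large, and the proof of Lemma~\ref{lem:phi}(i) shows that $\bbbG_n$ is not magnetized at $\beta$. Hence $\liminf\beta_c(\bbbG_n)\ge\beta_c(\Z^d)$.

Conversely, let $0<\beta_0<\limsup\beta_c(\bbbG_n)$, so that $\bbbG_n$ is not magnetized at $\beta_0$ along a subsequence. Apply \eqref{eq:locglob} with $E=\Lambda_{2\ell}$ on the torus $(\Z/2N\Z)^r\times(\Z/2n\Z)^{d-r}$. Let $N\to\infty$, and then let $n\to\infty$ along the subsequence. The zero mode vanishes in the first limit, exactly as in Lemma~\ref{lem:irb}. The sum over momenta is eventually at most $C\ell^{2-d}$, since $|\bk|^{-2}$ is locally integrable on $\R^r$. Thus $\chi_\ell(\beta_0)\le C\ell^2/\beta_0$ on $\Z^d$ for every $\ell$. Theorem~\ref{thm:core} and Lemma~\ref{lem:phi}(i) give $m^*(\beta)=0$ for all $\beta<\beta_0$, that is, $\beta_0\le\beta_c(\Z^d)$.
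\end{proof}

Propositions~\ref{prop:beat} and \ref{prop:bubble} also hold for the nearest-neighbour model on $\Z^3$, where they restrict what an intermediate phase could look like. Let $\tilde\beta_c$ be the supremum of the $\beta$ for which $G_\beta$ decays exponentially. By Lemmas~\ref{lem:phi} and \ref{lem:irb} and by \eqref{eq:shell}, every $\beta\in(\tilde\beta_c,\beta_c)$ would satisfy
\[
\sum_{x\in\Z^3}\frac{G_\beta(x)^2}{1+|x|}<\infty\qquad\text{and}\qquad\sum_{x\in\Z^3}G_\beta(x)^2=\infty .
\]
In terms of a decay $G_\beta(x)\approx|x|^{-1-\eta}$, this leaves room for an interval of temperatures with $0<\eta\le1/2$. In that range the right-hand side of \eqref{eq:formal} is finite, so a further idea is needed.

\begin{question}
Prove that $\tilde\beta_c=\beta_c$ for the nearest-neighbour XY model on $\Z^3$.
\end{question}

The infrared bound is available for spins with any number of components, but we used Ginibre's duplication at almost every step.

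\begin{question}
Prove an analogue of Theorem~\ref{thm:nn} for the classical Heisenberg model.
\end{question}

\end{document}
```

The preamble also needs the line `\newcommand{\bbbG}{\mathbb G}`, which is used in Section 5.
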